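\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\V}{\mathbb V}
\newcommand{\D}{\mathbb D}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\varkappa}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\pagestyle{plain}
\title{Local Smoothing for Non-Archimedean Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the pseudo-differential equation with the symbol
$|\xi_0^2-r(\bxi)|^\alpha$, where $r$ is an anisotropic quadratic form in
$n\ge2$ variables over a non-Archimedean local field of characteristic
different from 2. For every $\ka\ge2$ we find, up to the endpoint, the
smoothness of the Cauchy data needed for a space-time $L_\ka$-estimate of
the solution. This proves the non-Archimedean counterpart of Sogge's local
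smoothing conjecture. We also prove the square function estimate for the
light cone at the critical exponent $2n/(n-1)$.
\end{abstract}

\bigskip
{\bf Key words: }\ local field, wave equation, local smoothing, square
function, Lubin--Tate module

{\bf MSC 2020}. Primary: 11S80; 35S10. Secondary: 42B15; 11S31.

\section{INTRODUCTION}

Let $K$ be a non-Archimedean local field, $\operatorname{char}K\ne2$. Among
pseudo-differential equations for complex-valued functions on $K^{n+1}$
(see \cite{K01,VVZ}), the one with the geometry of the classical wave
equation is $\square^\alpha u=0$, where $\square^\alpha$ has the symbol
$|\xi_0^2-r(\bxi)|^\alpha$, $\alpha>0$, and $r$ is an anisotropic quadratic
form on $K^n$. Kochubei \cite{K08} pointed out that very little was known
about these hyperbolic equations. He introduced instead an equation
satisfied by all plane waves, solved a Cauchy problem for it, and obtained
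$L_\ka$-estimates without loss of smoothness. The characteristic set of
that equation is open, so curvature plays no role there.
Z\'u\~niga-Galindo proved decay estimates for equations of wave type
\cite{Z06} and posed a Cauchy problem for $p$-adic Klein--Gordon equations
\cite{Z14}.

Over $\mathbb R$, the central question about $L_\ka$-estimates for waves
has been Sogge's local smoothing conjecture \cite{S}, which implies the
Bochner--Riesz, restriction and Kakeya conjectures. Guth, Wang and Zhang
\cite{GWZ} proved it for $n=2$ through the square function estimate for the
cone, following the scheme of \cite{MSS}. In 2026, OpenAI gave proofs for
$n=3$ \cite{O} (see \cite{T} for the square function in this dimension) and
then for all $n$. The latter proof, described in \cite[Sect.~1.3.3]{LR},
uses a quaternionic Monge--Amp\`ere equation and the maximum principle,
which are not available over $K$. In the non-Archimedean case the Kakeya
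conjecture was proved by Arsovski \cite{A} and Salvatore \cite{Sa}, and
there are restriction, square function and decoupling estimates for
paraboloids and curves \cite{HW1,HW2,GLY,J}. We know of no earlier sharp
local smoothing estimate over $K$.

In this paper we prove the local smoothing conjecture for all the
hyperbolic equations mentioned above. The solution with Cauchy data
$\varphi_0,\varphi_1$ satisfies
\begin{equation}\label{main}
\|u\|_{L_\ka(O\times K^n)}\le
C\left(\|\varphi_0\|_{s,\ka}+\|\varphi_1\|_{s-1,\ka}\right)
\end{equation}
whenever $2\le\ka<\infty$ and
$$
s>s(\ka)=\max\left\{0,\ \frac{n-1}2-\frac n\ka\right\},
$$
and \eqref{main} is false for $s<s(\ka)$ (Theorem 2). Here $O$ is the ring
of integers of $K$ and $\|\cdot\|_{s,\ka}$ is the Sobolev norm. Thus an
arbitrarily small loss of smoothness suffices up to $\ka=2n/(n-1)$. In the
same range we prove the square function estimate for the cone
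$\tau\eta+Q(\xi)=0$ in $K^{n+1}$, with $Q$ anisotropic (Theorem 1). An
anisotropic form over $K$ has at most four variables, so Theorem 2 concerns
$n=2,3,4$ and Theorem 1 concerns $n=2,\ldots,5$. For isotropic $Q$ the
square function estimate is false, and we make no claim about local
smoothing.

The starting point is the idea of Arsovski and Salvatore to identify points
of $K/O$ with torsion points of a formal group and to apply Dvir's
polynomial method \cite{D} there. In order to pass from sets of lines to
interfering waves, we use the valuation of the auxiliary polynomial as a
{\it weight} in an $L_2$-estimate. Section 3 establishes a multilinear
inequality for such weights; it is an analytic relative of the
Schwartz--Zippel lemma with multiplicities \cite{DKSS}. In Section 4 we
combine it with the broad--narrow method of Bourgain and Guth \cite{BG} and
obtain a weighted inequality for the paraboloid. In Section 5 we
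approximate the cone by parabolic cylinders, as in \cite{PS}. Ordinary
vanishing of order $\mu$ imposes about $\mu^{n+1}$ conditions on a
polynomial, which is too many for the critical exponent. We therefore
restrict the polynomial to the analytic hypersurface on which the
Lubin--Tate logarithm takes values in the light cone. There only about
$\mu^n$ conditions are needed.

\section{Preliminaries}

{\bf 2.1. Boxes.} Let $\beta$ be a prime element of $K$ and $q$ the
cardinality of the residue field, so that $|\beta|=q^{-1}$. On $K^N$ we use
the maximum norm $\|\cdot\|$, the balls $B_j=\beta^{-j}O^N$, the Haar
measure with $|B_0|=1$, and the Fourier transform
$\widetilde u(\xi)=\mathcal Fu(\xi)=\int\chi(x\cdot\xi)u(x)\,dx$, where
$\chi$ is a character of rank zero. Up to Section 6, a function $u$ always
belongs to the space $\mathcal D$ of locally constant functions with
compact support. The support of $\widetilde u$ is called the {\it spectrum}
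of $u$.

A {\it lattice} is a compact open $O$-submodule $L\subset K^N$, and a
{\it box} is a coset of a lattice. Put $L^*=\{\xi:\ \xi\cdot L\subset O\}$.
If the spectrum of $u$ lies in a coset of $L^*$, then $|u|$ is
$L$-invariant, and the spectrum of $u1_{z+L}$ lies in the same coset.
Functions with spectra in different cosets of $L^*$ are orthogonal on each
coset of $L$.

We also use the standard random translation argument: if $S$ is a non-empty
subset of a finite abelian group $G$, then at most $2\,\#G/\#S$ translates
of $S$ cover at least half of $G$. Indeed, $\lceil\#G/\#S\rceil$
independent random translates miss a given point with probability less than
$1/2$.

\medskip
{\bf 2.2. The Lubin--Tate module.} Let $\mathcal K$ be the completed
algebraic closure of $K$, with the valuation $v$, $v(\beta)=1$, the ring of
integers $\mathcal O$ and the maximal ideal $\mathfrak m$. Put
$\gamma=q/(q-1)\in(1,2]$. By \cite{LT}, there are power series $X\oplus Y$
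and $[a](X)$, $a\in O$, with coefficients in $O$ and
$[\beta](X)=\beta X+X^q$, which make $\mathfrak m$ an $O$-module. We have
$v(x\ominus y)=v(x-y)$. The kernel of $[\beta^j]$ is isomorphic to
$O/\beta^jO$, and for $j\ge1$ its generators have the valuation
$\gamma q^{-j}$. The logarithm
$$
\log X=\lim_{j\to\infty}\beta^{-j}[\beta^j](X)
=X\prod_{j\ge0}\left(1+\beta^{-1}[\beta^j](X)^{q-1}\right)
$$
is an analytic $O$-linear map $\mathfrak m\to\mathcal K$. It is an
isometric automorphism of the disk $v>\gamma-1$, with an analytic inverse
$\exp$. Hence, if $P\in\mathcal O[[X_1,\ldots,X_N]]$ and
$w\in\mathfrak m^N$, then
\begin{equation}\label{cauchy}
\text{the coefficients of degree $i$ of $P(w\oplus\exp W)$ have
$v\ge-i(\gamma-1)$.}
\end{equation}

It is convenient to work with the universal cover (compare \cite{FF})
$$
\V=\{x=(x_0,x_1,\ldots):\ x_k\in\mathfrak m,\ [\beta](x_{k+1})=x_k\},
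$$
which is a vector space over $K$. Fix an element with $x_0=0$, $x_1\ne0$,
and use it to identify $K$ with a line in $\V$. Then
$v(w_k)=\gamma q^{-j-k}$ if $w\in K$, $|w|=q^j$, $j\ge1$. The $O$-module
$\D=\{x\in\V:\ v(x_0)\ge\gamma\}$ contains $O$. For $0<s\le\gamma$, the
inequality $v(\beta y+y^q)\ge s$ is equivalent to $v(y)\ge s/q$. Therefore
\begin{equation}\label{disk}
\beta^{-j}\D=\{x\in\V:\ v(x_k)\ge\gamma q^{-j-k}\}
\quad\text{for any }j,k\ge0.
\end{equation}
The map $\lambda x=\log x_0$ is $K$-linear from $\V$ to $\mathcal K$,
vanishes on $K$, and maps $\D$ onto $\{v\ge\gamma\}$. We apply it to
vectors coordinatewise.

\medskip
{\bf 2.3. Analytic functions.} The {\it hull} of a box $B=z+\sum Oe_i$ is
the set $B^\natural=z+\sum\D e_i\subset\V^N$. It does not depend on the
choice of $z$ and of the basis $e_1,\ldots,e_N$, and it increases with $B$.
A function of $z+\sum x^ie_i\in B^\natural$ is called {\it analytic} if,
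for some $k$, it is a power series in $x^1_k,\ldots,x^N_k$ converging on
the closed polydisk $v(x_k^i)\ge\gamma q^{-k}$. The number $k$ can always
be increased. An $O$-affine substitution acts on the $k$-th components by
power series over $\mathcal O$. Hence analyticity is independent of the
coordinates and is preserved by restriction to smaller boxes.

For a non-zero analytic function $F$, put
$$
\phi_F(B)=\min_{B^\natural}v(F).
$$
This is the Gauss valuation of the power series. It is finite and additive
on products. In particular, two non-zero analytic functions attain their
minima at a common point. Linear forms in $\lambda Z$, and power series
over $\mathcal O$ in the coordinates of $(\beta^lZ)_0$, $l\in\mathbb Z$,
are analytic functions of $Z$ on every hull.

\medskip
{\bf 2.4. Unions of lines.} The next lemma is a Nikodym form of the theorem
of Arsovski and Salvatore. The proof is theirs \cite{A,Sa}, preceded by a
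projective change of variables. It will be used only in Section 6.

\begin{lem}
Let $\mathbf R=O/\beta^kO$, $k\ge1$, $F\subset\mathbf R^n$,
$E\subset\mathbf R^{n+1}$. Suppose that for each $w\in F$ the set $E$
contains a line $\{(t,w+tb_w):\ t\in\mathbf R\}$. Then
$q^k\,\#F\le Ck^{n+1}\,\#E$.
\end{lem}

{\it Proof}. By random translations in $w$, it suffices to show that
$\#E\ge C^{-1}(q^k/k)^{n+1}$ if $\#F\ge q^{kn}/2$. Discard the points of
$E$ where $t$ is not a unit, and apply the map $(t,x)\mapsto(1/t,x/t)$. The
new set contains $(t,b_w+tw)$ for all units $t$ and all $w\in F$. Identify
$\mathbf R$ with the kernel of $[\beta^k]$. There is a polynomial $P(T,X)$
over $\mathcal O$, of degree at most $D=(\#E)^{1/(n+1)}$ in each variable,
which vanishes on the new set and has a non-zero reduction $\overline P$
modulo $\mathfrak m$. Fix representatives of $\mathbf R$ in $O$. For
$w\in F$, the series $P(T,b_w\oplus[w](T))$ has at least $q^k/2$ zeros in
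$\mathfrak m$. Hence $\ord\overline P(T,\overline{[w]})\ge q^k/2$, where
$\ord$ is the order in $T$.

On the other hand, $\ord(\overline{[a]}-\overline{[a']})=|a-a'|^{-1}$. If
$y$ is algebraic over the field of Laurent series in $T$ and $1\le j\le k$,
then those $a$ for which $\ord(\overline{[a]}-y)>q^{j-1}$ lie in one class
modulo $\beta^j$. Thus the mean over $a\in\mathbf R$ of
$\ord(\overline{[a]}-y)$, truncated to $[0,q^k]$, is at most $k+1$. Factor
$\overline P$ as a polynomial in $X_n$, its leading coefficient as a
polynomial in $X_{n-1}$, and so on. We find that the mean of
$\min\{q^k,\ord\overline P(T,\overline{[w]})\}$ over $w\in\mathbf R^n$ is
at most $D+nD(k+1)$. This mean is at least $q^k/4$. $\qquad\blacksquare$

\section{Potentials}

Let $\Omega\subset K^N$ be a box, and let $\phi$ assign a number in
$[0,\infty)$ to each box contained in $\Omega$. Write
$\phi_L(z)=\phi(z+L)$. We call $\phi$ a {\it potential} on $\Omega$ if the
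following conditions hold for every box $B=z+L'\subset\Omega$.

\begin{itemize}
\item[(P1)] If $L\subset L'\subset\beta^{-j}L$, then
$\phi(B)\le\phi_L\le q^{2j}\phi(B)$ on $B$.
\item[(P2)] Let $e_1,\ldots,e_N$ be a basis of $L$, and let
$L'=L+\sum_{i\le N'}\beta^{-m}Oe_i$, where $1\le N'\le N$, $m\ge1$. If
functions $\rho_i\ge0$, $i\le N'$, are invariant under
$L+\beta^{-m}Oe_i$ respectively, then
$$
\int_B\phi_L\min_i\rho_i\le17m\,\phi(B)\sum_i\int_B\rho_i .
$$
\end{itemize}

These conditions are invariant under invertible affine maps. They also pass
to slices: if $\Omega'\times I\subset\Omega$ is a product of boxes, then
$B'\mapsto\phi(B'\times I)$ is a potential on $\Omega'$.

\begin{prop}
Let $\Omega=z_0+L_0$. If $F\ne0$ is analytic on
$(z_0+\beta^{-1}L_0)^\natural$ and $v(F)\ge0$ there, then $\phi=\phi_F$ is
a potential on $\Omega$.
\end{prop}

{\it Proof}. In the setting of (P2), put the origin at $z$ and use the
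coordinates $x^i$ with respect to $e_i$. For a large $k$, $F$ is a power
series in $X_i=x^i_k$. Set $s_j=\gamma q^{-j-k}$. By \eqref{disk}, the hull
of a product of balls of radii $q^{j_i}\ge1$ containing $w$ becomes the
polydisk $v(X_i-w_k^i)\ge s_{j_i}$. By assumption, $v(F)\ge0$ on the
polydisk
\begin{equation}\label{domain}
v(X_i)\ge s_{m+1}\quad(i\le N'),\qquad v(X_i)\ge s_1\quad(i>N').
\end{equation}
For $w\in B$, let $F_\nu(w)$ be the Taylor coefficients of $F$ at $w_k$.
For real vectors $r$ bounded below as in \eqref{domain}, put
$$
V(w,r)=\min_\nu\{v(F_\nu(w))+\nu\cdot r\},
$$
and call $\nu$ {\it dominant} if it gives the minimum. This is the Gauss
valuation on the polydisk $v(X_i-w^i_k)\ge r_i$. It is concave and
non-decreasing in $r$, and does not change when the center moves within the
polydisk.

First take $N'=N$, $m=1$. Concavity on the diagonal, at the points
$s_2<s_1<s_0$, gives
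$\phi_L\le\frac{s_0-s_2}{s_1-s_2}\phi_{\beta^{-1}L}
=(q+1)\phi_{\beta^{-1}L}$. Since $\phi$ decreases as the box grows and
$q+1\le q^2$, this implies (P1).

To prove (P2), we subdivide $B$ into cosets of $L$ by a branching process.
A state consists of a product of balls $I_1\times\cdots\times I_N$, a point
$w$ in it, a vector $r$, and weights $p_i>0$, $i\le N'$. For $i>N'$ we
always have $I_i=O$, $r_i=s_0$; below, $i\le N'$. The side $I_i$ has
{\it level} $j$ if its radius is $q^j$. We maintain the following property:
\begin{equation}\label{inv}
\sum_i\nu_i/p_i\le H\quad\text{for some dominant }\nu.
\end{equation}
Initially the box is $B$, $w=0$, $r_i=(s_m+s_{m+1})/2$, and $p_i=1$. Then
$V\le\phi(B)$. Since $r_i-s_{m+1}\ge s_m/4$ and $v(F)\ge0$ on
\eqref{domain}, the property \eqref{inv} holds with $H=4\phi(B)/s_m$. We
alternate two operations. Each of them multiplies $H$ by a factor as close
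to 1 as we wish, so we can keep $H\le8\phi(B)/s_m$.

{\it Motion.} At the start, $r_i<s_j$ for each side of level $j\ge1$.
Decrease the weights slightly, so that the corresponding numbers
$p_i(s_j-r_i)$ become distinct. Let all $r_i$ grow with the speeds $1/p_i$
until one of these sides reaches $r_i=s_j$. If all the sides have level 0,
continue instead until all $r_i\ge s_0$, and stop. The function $V$ is
concave in time, with initial slope at most $H$. Hence it grows at a rate
at most $H$, and after any positive time {\it every} dominant $\nu$
satisfies the inequality in \eqref{inv}.

{\it Splitting.} Suppose that $r_i=s_j$, where $j\ge1$ is the level of
$I_i$. Divide $I_i$ into $q$ balls of radius $q^{j-1}$. In the resulting
boxes choose points $w^{(1)},\ldots,w^{(q)}$ differing from $w$ only in the
$i$-th coordinate. The corresponding values of $X_i$ have pairwise
differences of valuation $s_j$, and $V(w^{(a)},r)=V(w,r)$. Take a dominant
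$\nu$ with the largest $\nu_i$. Let $g(X_i)$ be the coefficient of
$\prod_{i'\ne i}(X_{i'}-w_k^{i'})^{\nu_{i'}}$ in $F$, the product being
over all the other $N-1$ variables. By the Newton polygon, $g$ has exactly
$\nu_i$ zeros in the disk $v(X_i-w^i_k)\ge s_j$. Let $n_a$ be the number of
those in the open disk of the same radius about the $a$-th center. Then
$\sum n_a\le\nu_i$, and the expansion of $g$ about this center attains its
Gauss valuation in degree $n_a$. Thus $\nu$, with $\nu_i$ replaced by
$n_a$, is dominant at $(w^{(a)},r)$. Choose $\pi_a>0$ with $\sum\pi_a=1$
and $n_a/\pi_a\le(1+\eps)\nu_i$, where $\eps>0$ is as small as we wish. In
the $a$-th box replace $p_i$ by $\pi_ap_i$. This preserves \eqref{inv}.

Each branch ends, after $mN'$ splittings, in a coset of $L$. For $x\in B$
and $0\le j\le m$, let $p_{ij}(x)$ be the weight $p_i$ on the branch of $x$
at the moment when the $i$-th side acquires level $j$. On this branch $r_i$
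reaches $s_0$ within the time $\sum_jp_{ij}(x)s_j$. At the end,
$V\ge\phi_L(x)$. Consequently,
$$
\phi_L\le\sum_ig_i,\qquad
g_i=\phi(B)\Bigl(1+8\sum_{j=0}^mq^{m-j}p_{ij}\Bigr).
$$

Consider a segment $x+\beta^{-m}Oe_i$. The function $p_{ij}$ is constant on
each of its $q^{m-j}$ subsegments of radius $q^j$. The sum of these
$q^{m-j}$ values is at most 1, because a splitting in the direction $i$
distributes the weight $p_i$, whereas the other operations neither divide a
subsegment nor increase $p_i$. Hence the mean of $g_i$ over the segment is
at most $(8m+9)\phi(B)\le17m\phi(B)$. Since $\rho_i$ is constant on the
segment and $\phi_L\min\rho_i\le\sum g_i\rho_i$, we obtain (P2).
$\qquad\blacksquare$

\section{The Paraboloid}

{\bf 4.1. A weighted inequality.} Let $Q$ be an anisotropic quadratic form
on $K^d$, $d\ge0$, with coefficients in $O$. Then
$|Q(\xi)|\ge c_0\|\xi\|^2$ for some $c_0>0$. Define the symmetric matrix
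$A$ by $Q(\xi+\zeta)=Q(\xi)+A\xi\cdot\zeta+Q(\zeta)$. Since
$\|A\xi\|\ge|2|c_0\|\xi\|$, the matrix $\beta^{c_1}A^{-1}$ is integral for
an integer $c_1\ge0$ depending only on $c_0$ and $K$. Put
$$
\Sigma_m=\{(\tau,\xi)\in K\times O^d:\ |\tau+Q(\xi)|\le q^{-2m}\}.
$$
A {\it cap of level} $m$ is a ball $\theta=\omega+\beta^mO^d\subset O^d$.
Let $u_\theta$ be the part of $u$ with the frequencies $\xi\in\theta$. The
part of $\Sigma_m$ over $\theta$ is a coset of $T_\theta^*$, where
$$
T_\theta=\{(t,x):\ |t|\le q^{2m},\ \|x-tA\omega\|\le q^m\}.
$$
Let $D_d(m)\ge1$ be the least constant such that
\begin{equation}\label{par}
\int_\Omega|u|^2\phi_{B_0}\le
D_d(m)\sum_{\theta\text{ of level }m}\ \int_\Omega|u_\theta|^2\phi_{T_\theta}
\end{equation}
for all such $Q$ with a given $c_0$, all $u$ with spectrum in $\Sigma_m$,
all balls $\Omega$ of radius $q^{2m}$, and all potentials $\phi$ on
$\Omega$. By (P1) and the Cauchy inequality, $D_d(m)\le q^{(d+4)m}$.

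\begin{prop}
For every $\eps>0$, $D_d(m)\le C_\eps q^{\eps m}$.
\end{prop}

Before the proof we make two observations. Let $u$ have spectrum in
$\Sigma_{m+m'}$, and let $\theta=\omega+\beta^mO^d$. The substitution
$(t,x)\mapsto(\beta^{-2m}t,\beta^{-m}x+\beta^{-2m}tA\omega)$ maps $B_0$
onto $T_\theta$, and turns $u_\theta$ into a character times a function
with spectrum in $\Sigma_{m'}$. Therefore, on a ball $\Omega$ of radius at
least $q^{2(m+m')}$,
\begin{equation}\label{resc}
\int_\Omega|u_\theta|^2\phi_{T_\theta}\le D_d(m')
\sum_{\theta'\subset\theta}\int_\Omega|u_{\theta'}|^2\phi_{T_{\theta'}},
\end{equation}
where $\theta'$ has level $m+m'$. In particular,
$D_d(m+m')\le D_d(m)D_d(m')$.

The second observation is the place where anisotropy is essential.

\begin{lem}
Let $d,a\ge1$. Suppose that the spectrum of $u$ lies in the part of
$\Sigma_a$ where $|\nu\cdot(\xi-\omega_0)|\le q^{-a-c_1}$, for some
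$\omega_0\in O^d$ and $\|\nu\|=1$. Then, on balls $\Omega$ of radius at
least $q^{2a+c_1}$, the inequality \eqref{par} with $m=a$ holds with the
constant $CaD_{d-1}(a)$.
\end{lem}

{\it Proof}. Using the above substitution with $m=0$ and a matrix from
$GL_d(O)$, we may assume that $|\xi_d|\le q^{-a-c_1}$ on the spectrum.
Write $\xi=(\xi',\xi_d)$. Let $Q'(\xi')=Q(\xi',0)$, let $A'$ be its matrix,
and define $w$ by $A(\xi',0)=(A'\xi',A'w\cdot\xi')$. The form $Q'$ admits
the same $c_0$, so $\beta^{c_1}w$ is integral. With $\zeta=\xi'+\xi_dw$ we
have $Q(\xi)=Q'(\zeta)+Q(-\xi_dw,\xi_d)$. Thus, on the spectrum,
$\zeta\equiv\xi'\pmod{\beta^a}$ and $|\tau+Q'(\zeta)|\le q^{-2a}$.

Use the coordinates $(t,x',y)$, $y=x_d-w\cdot x'$, dual to
$(\tau,\zeta,\xi_d)$. The function $u$ is invariant under shifts of $y$ by
$\beta^{-a-c_1}O$. By (P1), $\phi_{B_0}\le q^{2c_1}\phi_L$, where
$L=O^d\times\beta^{-c_1}O$. Partition $\Omega$ into boxes
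$\Omega'\times I$, where $\Omega'$ and $I$ are balls of radii $q^{2a}$ and
$q^{c_1}$. Apply \eqref{par} for $Q'$ to the slices. We get the required
sum, with the weights corresponding to the lattices
$T_{\theta'}\times\beta^{-c_1}O$, where $\theta=\theta'\times\beta^aO$.
Since $|u_\theta|$ is invariant under
$T_{\theta'}\times\beta^{-a-c_1}O$, (P2) with $N'=1$ allows us to pass to
this larger lattice at the cost of a factor $17a$. Finally, the larger
lattice contains $T_\theta$, because $y$ vanishes on the vector
$(1,A(\omega',0))$. It remains to use (P1). $\qquad\blacksquare$

\medskip
{\bf 4.2. Proof of Proposition 2.} If $d=0$, then $u$ is constant on
$\Omega$, and $D_0(m)\le34m$ by (P2). Let $d\ge1$, and assume the assertion
for $d-1$. Fix an integer $J\ge3$, take a large integer $a$, and put
$b=Ja$, $m=Jb$. Denote by $\mathcal E$ the sum on the right of \eqref{par}.

For a cap $\sigma=\omega_\sigma+\beta^bO^d$ and $2\le j\le J$, let
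$\rho_{j,\sigma}(z)$ be the mean of $|u_\sigma|^2$ over $z+B_{jb}$. Put
$\rho=\sum_\sigma\rho_{J,\sigma}$. By orthogonality,
$\rho=\sum_\theta|u_\theta|^2$. Since
$T_\theta=B_m+\beta^{-2m}O\,(1,A\omega)$, (P2) gives
\begin{equation}\label{top}
\int_\Omega\phi_{B_m}\rho\le17m\,\mathcal E.
\end{equation}

{\it Transversal caps.} Call $\sigma_0,\ldots,\sigma_d$ transversal if the
module generated by the vectors $\omega_{\sigma_i}-\omega_{\sigma_0}$
contains $\beta^{a+c_1}O^d$. Then the vectors $e_i=(1,A\omega_{\sigma_i})$
form a basis of a lattice $\Lambda$ with
$B_{-a-2c_1}\subset\Lambda\subset B_0$. Let $U_j\subset\Omega$ be the set
where $\max_i\rho_{j',\sigma_i}\le q^a\min_i\rho_{j',\sigma_i}$ for all
$j'=j,\ldots,J$, and put
$$
I_j=\int_{U_j}\phi_{B_{jb}}\min_i\rho_{j,\sigma_i}.
$$

Let $j<J$. The spectrum of $\rho_{j,\sigma}$ consists of differences of
points $(\tau,\xi),(\tau',\xi')\in\Sigma_m$ with $\xi,\xi'\in\sigma$ and
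$\|\xi-\xi'\|\le q^{-jb}$. For such points, modulo $\beta^{2m}$,
$$
\tau-\tau'+A\omega_\sigma\cdot(\xi-\xi')\equiv
A(\omega_\sigma-\xi')\cdot(\xi-\xi')-Q(\xi-\xi')\in\beta^{(j+1)b}O.
$$
Hence $\rho_{j,\sigma_i}$ is invariant under $\beta^{-(j+1)b}Oe_i$. Apply
(P2) with $L=\beta^{-jb}\Lambda$ and $L'=\beta^{-b}L$. By (P1),
$\phi_{B_{jb}}\le\phi_L$ and $\phi_{L'}\le Cq^{2a}\phi_{B_{(j+1)b}}$. The
set $U_{j+1}$ contains $U_j$ and is a union of cosets of $B_{(j+1)b}$.
Therefore
$$
I_j\le Cbq^{2a}\int_{U_{j+1}}\phi_{B_{(j+1)b}}\sum_i\rho_{j+1,\sigma_i}
\le Cbq^{3a}I_{j+1}.
$$
Together with \eqref{top}, this yields
\begin{equation}\label{broad}
I_2\le C_Jm^Jq^{3b}\,\mathcal E.
\end{equation}

{\it Classes of caps.} Fix a ball $\Delta\subset\Omega$ of radius $q^{2b}$.
All $\rho_{j,\sigma}$ are constant on it. The caps with
$\rho_{2,\sigma}\le q^{-2m}\rho$ form the {\it negligible} class. For the
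other caps,
$$
q^{-(d+3)m}\rho\le\rho_{j,\sigma}\le q^{(d+1)m}\rho,\qquad 2\le j\le J.
$$
Divide them into classes according to the integers
$\lfloor a^{-1}\log_q\rho_{j,\sigma}\rfloor$, $2\le j\le J$. The number of
classes is at most $C_J$, independently of $a$. It is thus enough to
estimate $\int_\Delta|u_S|^2\phi_{B_0}$, where
$u_S=\sum_{\sigma\in S}u_\sigma$, for each class $S$.

For the negligible class, (P1) and orthogonality give the bound
$q^{db}\int_\Delta\phi_{B_m}\rho$, which is summed over $\Delta$ by
\eqref{top}.

If another class $S$ contains transversal caps
$\sigma_0,\ldots,\sigma_d$, then $\Delta\subset U_2$ for these caps, and in
the same way
$$
\int_\Delta|u_S|^2\phi_{B_0}\le
q^{4b+db+a}\int_\Delta\phi_{B_{2b}}\min_i\rho_{2,\sigma_i}.
$$
We sum over $\Delta$, applying \eqref{broad} to each of the at most
$q^{d(d+1)b}$ transversal collections.

Suppose finally that $S$ contains no transversal collection. Every
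generating set of a lattice contains a basis. Hence the module generated by
the differences $\omega_\sigma-\omega_{\sigma_0}$, where $\sigma\in S$ and
$\sigma_0\in S$ is fixed, does not contain $\beta^{a+c_1}O^d$. By the
elementary divisor theorem, $u_S$ satisfies the assumption of Lemma 2 (note
that $b\ge a+c_1$). This lemma and \eqref{resc} give
$$
\int_\Delta|u_S|^2\phi_{B_0}\le CaD_{d-1}(a)D_d(b-a)
\sum_{\sigma\in S}\int_\Delta|u_\sigma|^2\phi_{T_\sigma}.
$$
Extend the sum to all $\sigma$, sum over $\Delta$, and use \eqref{resc}
once more.

Collecting the three cases, we get
$$
D_d(m)\le C_J\left\{m^Jq^{C'b}+aD_{d-1}(a)D_d(b-a)D_d(m-b)\right\},
$$
where $C'$ depends only on $d$. By submultiplicativity, the limit
$\delta=\lim m^{-1}\log_qD_d(m)$ exists. Letting $a\to\infty$, we find that
$J^2\delta\le\max\{C'J,(J^2-1)\delta\}$. As $J$ is arbitrary, $\delta=0$.
$\qquad\blacksquare$

\section{The Light Cone}

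{\bf 5.1. Planks.} Let $n=d+1\ge2$, and let $Q$ be as in Section 4. Points
of $K^{n+1}$ are written as $z=(t,x,y)$, $x\in K^d$, and frequencies as
$(\tau,\xi,\eta)$. Put
$$
\Gamma_k=\{(\tau,\xi,\eta):\ |\eta|=1,\ \xi\in O^d,\
|\tau+Q(\xi)/\eta|\le q^{-2k}\}.
$$
From now on $u_\theta$ is the part of $u$ with $\xi/\eta\in\theta$. Fix
$\eps>0$. By Proposition 2 we can fix $m\ge1$ with $2D_d(m)\le q^{\eps m}$.
Set
$$
l'=2q^{4m}(2m+3),\qquad l=l'+4m+2c_1+3,
$$
and let $\Gamma_k'$ be the part of $\Gamma_k$ where $\eta\in1+\beta^lO$.
Constants may depend on $m$ and $l$, but not on $k$.

The light cone in the physical space is the zero set of
$\mathcal Q(t,x,y)=ty+Q(A^{-1}x)$. It is preserved by the maps
\begin{gather*}
g_\omega(t,x,y)=(t,\ x+tA\omega,\ y-\omega\cdot x-tQ(\omega)),
\quad\omega\in O^d,\\
\delta_j(t,x,y)=(\beta^{-2j}t,\ \beta^{-j}x,\ y).
\end{gather*}
They satisfy $g_\omega g_{\omega'}=g_{\omega+\omega'}$ and
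$\delta_jg_\omega=g_{\beta^j\omega}\delta_j$. For
$\theta=\omega+\beta^jO^d$, the cosets of the lattice
$$
\Pi_\theta=g_\omega\delta_j(O^n\times\beta^{-l}O)
$$
are called $\theta$-{\it planks}, or planks of level $j$. If $j\le k$, then
the transpose of $g_\omega\delta_j$ maps the part of $\Gamma'_k$ over
$\theta$ onto $\Gamma'_{k-j}$, and takes subcaps of $\theta$ to caps. In
particular, for $j=k$ this part is a coset of $\Pi_\theta^*$.

\medskip
{\bf 5.2. Weights on planks.} Let $P$ be a power series over $\mathcal O$
in $n+1$ variables. For $Z=(T,X,Y)\in\V^{n+1}$, write
$P[Z]=P((\beta^lZ)_0)$. For a plank $\Pi$ of level $j$, put
\begin{equation}\label{psi}
\psi(\Pi)=\inf\left\{v(P[Z]):\ Z\in\Pi^\natural,\
\mathcal Q(\lambda Z)=0,\ v(\lambda T)=\gamma-2j\right\}.
\end{equation}
The last condition says that $v(\lambda T)$ takes its least value on
$\Pi^\natural$. Set $\psi_\theta(z)=\psi(z+\Pi_\theta)\in[0,\infty]$, with
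the convention $0\cdot\infty=0$.

\begin{prop}
If $m$ divides $k$ and the spectrum of $u$ lies in $\Gamma_k'$, then
$$
\int|u|^2\psi_{O^d}\le
q^{\eps k}\sum_{\theta\text{ of level }k}\ \int|u_\theta|^2\psi_\theta.
$$
\end{prop}

{\it Proof}. It suffices to prove, for a cap $\theta=\omega+\beta^jO^d$
with $j+m\le k$, that
\begin{equation}\label{step}
\int|u_\theta|^2\psi_\theta\le
2D_d(m)\sum_{\theta'\subset\theta}\int|u_{\theta'}|^2\psi_{\theta'},
\end{equation}
where $\theta'$ has level $j+m$. Let $\Omega=B_{2m}\subset K^n$. We prove
\eqref{step} on each box $\Phi(\Omega\times\beta^{-l}O)$, where
$\Phi(Z)=z+g_\omega\delta_jZ$, $z\in K^{n+1}$.

Since $l\ge2m$, the spectrum of $u_\theta\circ\Phi$ lies in
$\Gamma_m'=\Sigma_m\times(1+\beta^lO)$, and on this set
$\xi/\eta\equiv\xi\pmod{\beta^m}$. The planks occurring in \eqref{step} are
the sets $\Phi(B\times\beta^{-l}O)$, where $B\subset\Omega$ is a unit ball
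(on the left) or a {\it tube}, that is a coset of $T_\sigma$ with $\sigma$
of level $m$ (on the right). Write $\psi(B)$ for their weights. After the
substitution $\Phi$, all the integrands are independent of
$y\in\beta^{-l}O$. Thus \eqref{step} will follow from \eqref{par} on the
slice $y=0$, once we find a potential $\phi$ on $\Omega$ such that
\begin{equation}\label{compare}
\psi(B)\le\phi(B)\ \text{ for unit balls},\qquad
\phi(B)\le2\psi(B)\ \text{ for tubes}.
\end{equation}
Let $\psi_*$ be the least value of $\psi$ on the tubes. If $\psi_*=\infty$,
then \eqref{step} is trivial on our box, so we assume $\psi_*<\infty$.

The map $g_\omega\delta_j$ fixes the $y$-axis pointwise. For
$Y\in\beta^{-l}\D$ we have $(\beta^lY)_0=\exp(\beta^l\lambda Y)$. Hence, by
\eqref{cauchy},
$$
P[\Phi(T,X,Y)]=\sum_{i\ge0}P_i(T,X)(\beta^l\lambda Y)^i,
$$
where the functions $P_i$ are analytic on every hull and $v(P_i)\ge-i$. For
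$\lambda T\ne0$, the equation $\mathcal Q(\lambda Z)=0$ reads
$\beta^l\lambda Y=U_1/U_0$, where
$$
U_0=\beta^{2m+1}\lambda T,\qquad U_1=-\beta^{l+2m+1}Q(A^{-1}\lambda X).
$$
On $B_{2m+1}^\natural$ we have $v(U_0)\ge0$ and $v(U_1)\ge l-2m-2c_1+1$.

For a unit ball or a tube $B$, let $B^\circ\subset B^\natural$ be the set
where $v(U_0)$ takes its least value $a_B$. Then $0\le a_B\le2m+3$, so
$v(U_1/U_0)\ge l'+1$ on $B^\circ$. In particular, the above equation has a
solution $Y\in\beta^{-l}\D$ at every point of $B^\circ$. Therefore
$$
\psi(B)=\inf_{B^\circ}v\Bigl(\sum_{i\ge0}P_i\,(U_1/U_0)^i\Bigr),
$$
and the $i$-th term has valuation at least $il'$.

We truncate this series and clear the denominator. Put
$$
i_0=\left\lfloor\frac{\psi_*}{2m+3}\right\rfloor,\qquad
F=\sum_{i\le i_0}P_iU_1^iU_0^{i_0-i},\qquad\Theta=(i_0+1)l'.
$$
Then $F$ is analytic and $v(F)\ge0$ on $B_{2m+1}^\natural$. Also
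$i_0a_B\le\psi_*$ and $\Theta>2q^{4m}\psi_*$. By Section 2.3, the minimum
of $v(F)$ on $B^\natural$ is attained on $B^\circ$. Consequently,
\begin{equation}\label{trunc}
\min\{\phi_F(B)-i_0a_B,\ \Theta\}=\min\{\psi(B),\ \Theta\}.
\end{equation}
Taking a tube with $\psi(B)=\psi_*$, we see that $F\ne0$ and
$\phi_F(\Omega)\le2\psi_*$. By Proposition 1, $\phi_F$ is a potential on
$\Omega$. By (P1), $\phi_F(B)\le2q^{4m}\psi_*<\Theta$ for all the unit
balls and tubes. Now \eqref{trunc} gives $\phi_F(B)=\psi(B)+i_0a_B$ for all
of them, and \eqref{compare} follows. $\qquad\blacksquare$

\medskip
{\bf 5.3. Exceptional sets.} Let $k\ge l$ be divisible by $m$, and put
$R=q^{2k}$. Below, all caps and planks have level $k$, unless stated
otherwise.

\begin{prop}
Let $M\subset B_{2k}$ be a non-empty union of unit balls. There are unions
of unit balls $E_\mu\subset B_{2k}$, indexed by at most $Ck$ positive
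integers $\mu$, such that
\begin{equation}\label{size}
|E_\mu|\le Ck^{n+1}\mu^n|M|
\end{equation}
and, for every $u$ with spectrum in $\Gamma'_k$,
\begin{equation}\label{levels}
\int_M|u|^2\le Ckq^{\eps k}\sum_\mu\frac1\mu\sum_\theta
\sum_{\Pi\subset E_\mu}\int_\Pi|u_\theta|^2.
\end{equation}
The last sum is taken over $\theta$-planks.
\end{prop}

{\it Proof}. Call the cosets of $B_l$ {\it cells}. Fix $\mu\ge1$. We say
that $P$ is {\it flat} at $z\in K^{n+1}$ if the homogeneous components of
degree less than $\mu$ of the series $P((\beta^lz)_0\oplus\exp W)$ are
divisible by $\mathcal Q(W)$ over $\mathcal K$. This property, like the
value $P[z]$, depends only on the cell of $z$. It amounts to
$$
\binom{\mu+n-1}{n}+\binom{\mu+n-2}{n}\le2\mu^n
$$
linear conditions on $P$. If $Z$ lies in the hull of the cell of $z$, then
$(\beta^lZ)_0=(\beta^lz)_0\oplus\exp W$, where $W=\beta^l\lambda Z$ has
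coordinates of valuation at least $\gamma$. If $P$ is flat at $z$ and
$\mathcal Q(\lambda Z)=0$, then $v(P[Z])\ge\mu$ by \eqref{cauchy}. A plank
of level 0 lies in a cell, so
\begin{equation}\label{bottom}
\psi_{O^d}(z)\ge\mu\quad\text{if $P$ is flat at $z$}.
\end{equation}

Let $\mathcal I$ be the $\mathcal O$-module of power series over
$\mathcal O$ which are flat at all points of $M$. Put
$$
E_\mu=\{z\in B_{2k}:\ v(P[z])\ge1\text{ for all }P\in\mathcal I\}.
$$
To prove \eqref{size}, suppose that $E_\mu$ is not empty. Choose at most
$2R^{n+1}/|E_\mu|$ translates $E_\mu+z_i$ covering half of $B_{2k}$. By
counting the conditions, we find a polynomial $P$ over $\mathcal O$, flat
on all the sets $M+z_i$, with some coefficient of valuation 0, whose degree
in each variable is at most
$$
D=\left(4\mu^n|M|R^{n+1}/|E_\mu|\right)^{1/(n+1)}.
$$
The translates $P[\,\cdot+z_i]$ belong to $\mathcal I$. Hence
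$v(P[z])\ge1$ on half of $B_{2k}$. Let $\phi$ be the potential given by
Proposition 1 for $P[\,\cdot\,]$. On the hull of a cell the values of
$P[\,\cdot\,]$ differ by elements of valuation at least $\gamma$, so
$\phi_{B_l}\ge1$ on half of $B_{2k}$. On the other hand,
$\phi(B_{2k})\le(n+1)D\gamma q^{l-2k}$ by \eqref{disk}. Now (P2), with
$N'=n+1$ and $\rho_i=1$, gives $1\le CkD/R$. This is \eqref{size}.

Next, there is a single $P\in\mathcal I$ with $v(P[z])<1$ on
$B_{2k}\setminus E_\mu$. Indeed, choose such a series for each of the
finitely many cells, and take a linear combination. The residues of its
coefficients must avoid finitely many hyperplanes, and the field
$\mathcal O/\mathfrak m$ is infinite.

For this $P$ we have $\psi(\Pi)<1$ on every plank $\Pi\subset B_{2k}$ not
contained in $E_\mu$. To see this, take $Z\in\Pi^\natural$ at which both
$v(P[Z])$ and $v(\lambda T)$ are minimal; then $v(P[Z])<1$. In the
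coordinates in which $\Pi$ is $O^n\times\beta^{-l}O$, we have
$v(Q(A^{-1}\lambda X)/\lambda T)\ge\gamma-2c_1\ge\gamma-l$. So we can
achieve $\mathcal Q(\lambda Z)=0$ by adding an element of $\beta^{-l}\D$ to
$Y$. This changes $P[Z]$ by an element of valuation at least $\gamma>1$.

Let $u'$ be any sum of the functions $u_\theta1_\Pi$, over $\theta$-planks
$\Pi\subset B_{2k}$ not contained in $E_\mu$. Its spectrum lies in
$\Gamma'_k$. By \eqref{bottom} and Proposition 3,
\begin{equation}\label{light}
\int_M|u'|^2\le q^{\eps k}\mu^{-1}\sum_\theta\int|u'_\theta|^2.
\end{equation}

Let $\mu$ run through $1,2,4,\ldots,\mu_*$, where $R^2\le\mu_*<2R^2$.
Redefine $E_1=\varnothing$, since \eqref{light} is trivial for $\mu=1$, and
put $E_{2\mu_*}=B_{2k}$, which agrees with \eqref{size}. Assign to each
plank $\Pi\subset B_{2k}$ the largest $\mu\le\mu_*$ with
$\Pi\not\subset E_\mu$. Then $\Pi\subset E_{2\mu}$. This splits
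$u1_{B_{2k}}$ into at most $Ck$ functions satisfying \eqref{light}, and
\eqref{levels} follows by the Cauchy inequality. $\qquad\blacksquare$

\medskip
{\bf 5.4. The square function.} For $u$ with spectrum in $\Gamma_k$, put
$S_ku=(\sum|u_\theta|^2)^{1/2}$, the sum being over the caps of level $k$.

\begin{teo}
Let $Q$ be an anisotropic form in $n-1\ge1$ variables with coefficients in
$O$, and let $2\le\ka\le\frac{2n}{n-1}$. For every $\eps>0$, all $k\ge0$
and all $u\in\mathcal D(K^{n+1})$ with spectrum in $\Gamma_k$,
$$
\|u\|_{L_\ka}\le C_\eps q^{\eps k}\|S_ku\|_{L_\ka}.
$$
\end{teo}

{\it Proof}. The case $\ka=2$ is the Plancherel identity. Let $\ka>2$, and
define $p\ge n$ by $1/p+2/\ka=1$. By the Cauchy inequality, we may assume
that $k\ge l$ and $m$ divides $k$. Split $u$ according to the class of
$\eta$ modulo $\beta^l$. Each projection is a convolution in $y$ with a
kernel of $L_1$-norm 1, and does not increase $\|S_ku\|_{L_\ka}$. After a
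dilation by a unit, we may assume that the spectrum lies in $\Gamma'_k$.

The double sum over $\theta$ and $\Pi$ in \eqref{levels} is at most
$|E_\mu|^{1/p}\|S_ku\|^2_{L_\ka(B_{2k})}$. Since $\mu^{n/p}\le\mu$, we get
\begin{equation}\label{weak}
\int_M|u|^2\le\mathcal A^2|M|^{1/p}
\end{equation}
for every union of unit balls $M\subset B_{2k}$, with
$\mathcal A=Ck^Cq^{\eps k/2}\|S_ku\|_{L_\ka(B_{2k})}$. The function $u$ is
constant on unit balls. By \eqref{weak}, the $i$-th largest of the values
of $|u|^\ka$ on these balls is at most $\mathcal A^\ka/i$. Hence
$\|u\|_{L_\ka(B_{2k})}\le Ck\mathcal A$. It remains to sum the $\ka$-th
powers over the cosets of $B_{2k}$. $\qquad\blacksquare$

\medskip
Anisotropy cannot be dropped. If $Q(\omega)=0$, $\|\omega\|=1$, let
$\widetilde u$ be the indicator of
$\beta^{2k}O\times(O\omega+\beta^{2k}O^d)\times(1+\beta^{2k}O)$. Then
$\|u\|_{L_\ka}=q^{k(1/2-1/\ka)}\|S_ku\|_{L_\ka}$.

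\section{The Cauchy Problem}

{\bf 6.1. Formulation.} Let $r$ be an anisotropic form on $K^n$, $n\ge2$,
and let $\mathcal C$ be the set of $\bxi\ne0$ for which $r(\bxi)$ is a
square. We assume that $\mathcal C\ne\varnothing$; otherwise
$\square^\alpha$ is elliptic. The intersection of $\mathcal C$ with the
unit sphere is compact and open.

As in \cite{Z14}, the second initial condition involves a twisted
derivative. Choose $j$ with $-1\notin1+\beta^jO$, $j\ge1$, and an odd
function $\sgn:K^\times\to\{\pm1\}$ which factors through the finite group
$K^\times/\beta^{\mathbb Z}(1+\beta^jO)$. Let $\partial$ be the operator
with the symbol $|\xi_0|\sgn\xi_0$. For $\bxi\in\mathcal C$, let $h(\bxi)$
be the square root of $r(\bxi)$ with $\sgn h(\bxi)=1$. This function is
continuous, and $h(\beta\bxi)=\beta h(\bxi)$. Consider the problem
\begin{equation}\label{CP}
\square^\alpha u=0,\qquad u(0,\cdot)=\varphi_0,\qquad
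(\partial u)(0,\cdot)=\varphi_1
\end{equation}
for functions $u(x_0,\mathbf x)$ whose Fourier transforms are finite
measures with compact support in $K^{n+1}\setminus\{0\}$. The operators act
on these measures by multiplication.

The equation means that $\widetilde u$ is carried by the two graphs
$\xi_0=\pm h(\bxi)$ over $\mathcal C$. If $m_\pm$ are the projections of
its two parts to $\mathcal C$, then the initial conditions read
$m_++m_-=\widetilde\varphi_0$, $|h|(m_+-m_-)=\widetilde\varphi_1$. Thus,
for $\varphi_0,\varphi_1\in\mathcal D(K^n)$, a solution exists exactly when
their spectra lie in $\mathcal C$. It is unique, and equals
$$
u(x_0,\cdot)=Wf_+(x_0,\cdot)+Wf_-(-x_0,\cdot),
$$
where
$$
Wf(x_0,\cdot)=\mathcal F^{-1}\bigl[\chi(-x_0h)\widetilde f\,\bigr],\qquad
\widetilde f_\pm=\tfrac12\left(\widetilde\varphi_0
\pm|h|^{-1}\widetilde\varphi_1\right).
$$
Put $\|\varphi\|_{s,\ka}=
\|\mathcal F^{-1}[\max(1,\|\bxi\|)^s\widetilde\varphi\,]\|_{L_\ka}$.

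\medskip
{\bf 6.2. Local smoothing.} We can now prove the main result.

\begin{teo}
Let $2\le\ka<\infty$. If $s>s(\ka)$, then the solution of \eqref{CP}
satisfies \eqref{main} for all $\varphi_0,\varphi_1\in\mathcal D(K^n)$ with
spectra in $\mathcal C$, with a constant independent of the data. If
$s<s(\ka)$, there is no such constant.
\end{teo}

{\it Proof}. We first show that, for every $s>s(\ka)$,
\begin{equation}\label{unit}
\|Wf\|_{L_\ka(|x_0|\le R)}\le CR^{1/\ka+s}\|f\|_{L_\ka},\qquad R\ge1,
\end{equation}
if the spectrum of $f\in\mathcal D(K^n)$ lies in
$\mathcal C\cap\{\|\bxi\|=1\}$. The Fourier projection onto a box is a
contraction in every $L_\ka$, $1\le\ka\le\infty$. By compactness, we may
therefore assume that the spectrum lies in a small ball about a point
$\bxi^0$. Put $h^0=h(\bxi^0)$.

Let $\mathbf b_1,\ldots,\mathbf b_d$ be a basis of the $r$-orthogonal
complement of $\bxi^0$. Introduce new frequency coordinates by
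$$
\xi_0=h^0(\eta-\tau),\qquad
\bxi=(\eta+\tau)\bxi^0+\sum_{i=1}^d\xi_i\mathbf b_i.
$$
Then $r(\bxi)-\xi_0^2=(2h^0)^2(\tau\eta+Q(\xi))$ with an anisotropic form
$Q$. We take the vectors $\mathbf b_i$ so short that the coefficients of
$Q$ lie in $\beta O$. In the dual coordinates, $y-t=2h^0x_0$, and the
initial hyperplane is $H=\{y=t\}$. The change of coordinates affects only
the constant in \eqref{unit}, and it suffices to consider $R=q^{2k}$ with
$k$ as in Section 5.3. The point $(h^0,\bxi^0)$ has become $(0,0,1)$. If
the ball is small enough, depending on $l$, then the function
$$
u=1_{\{|y-t|\le R\}}\,Wf
$$
belongs to $\mathcal D$ and has spectrum in $\Gamma'_k$. Also $u|_H=f$.

Use $(t,x)$ as coordinates on $H$. Restriction to $H$ takes the frequency
$(\tau,\xi,\eta)$ to $(\tau+\eta,\xi)$. Since $|Q(\xi)|<1$, the map
$\eta\mapsto\eta-Q(\xi)/\eta$ is an isometry on the units. It follows that
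the parts of $\Gamma'_k$ over different caps are taken to disjoint boxes.
Hence the functions $u_\theta1_\Pi$ are pairwise orthogonal on $H$, and
their sum there is $f$.

On the vector $e_\omega=g_\omega(1,0,0)$ the form $y-t$ takes the unit
value $-1-Q(\omega)$, and
$\beta^{-2k}Oe_\omega\subset\Pi_\theta\subset B_{2k}$ for
$\omega\in\theta$. Thus each $\theta$-plank $\Pi\subset B_{2k}$ equals
$(\Pi\cap H)+\beta^{-2k}Oe_\omega$, and
$\int_\Pi|u_\theta|^2=R\int_{\Pi\cap H}|u_\theta|^2$.

Take $M$ and $E_\mu$ as in Proposition 4. Let $F_\mu$ be the union of the
sets $\Pi\cap H$ over all planks $\Pi\subset E_\mu$. Apply Lemma 1 in
$B_{2k}/B_0$, with $y-t$ as the first coordinate. By \eqref{size},
$$
|F_\mu|\le Ck^{n+1}R^{-1}|E_\mu|\le Ck^{2n+2}\mu^nR^{-1}|M|.
$$
Let $g$ be the sum of the restrictions to $H$ of all $u_\theta1_\Pi$ with
$\Pi\subset E_\mu$. It is supported in $F_\mu$, and
$\|g\|_{L_2}^2=\langle f,g\rangle$ by orthogonality. Hence
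$\|g\|_{L_2}\le\|f\|_{L_2(F_\mu)}$. For $2<\ka\le\frac{2n}{n-1}$ and
$1/p+2/\ka=1$, we obtain
$$
\sum_\theta\sum_{\Pi\subset E_\mu}\int_\Pi|u_\theta|^2=R\|g\|_{L_2}^2
\le R\,|F_\mu|^{1/p}\|f\|^2_{L_\ka(H\cap B_{2k})}.
$$
Substitution into \eqref{levels} gives \eqref{weak} with
$$
\mathcal A=Ck^Cq^{\eps k/2}R^{1/\ka}\|f\|_{L_\ka(H\cap B_{2k})}.
$$
As before, $\|u\|_{L_\ka(B_{2k})}\le Ck\mathcal A$. Summing over the
translates of $B_{2k}$ by vectors of $H$, and taking $\eps$ small, we get
\eqref{unit} in this range of $\ka$. For $\ka=2$ it follows from the
Plancherel identity.

Further, $|u_\theta|$ attains its maximum on $H$, where $u_\theta$ is the
Fourier projection of $f$ onto a box. So
$\|u\|_{L_\infty}\le q^{dk}\|f\|_{L_\infty}=R^{(n-1)/2}\|f\|_{L_\infty}$.
Interpolation with the case $\ka=\frac{2n}{n-1}$ proves \eqref{unit} for
the larger $\ka$.

By a dilation, \eqref{unit} with $R=q^j$ is equivalent to the bound
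$\|Wf\|_{L_\ka(O\times K^n)}\le Cq^{js}\|f\|_{L_\ka}$ for spectra in
$\mathcal C\cap\{\|\bxi\|=q^j\}$. On this set the multiplier $|h|^{-1}$ has
norm at most $Cq^{-j}$, since it is locally constant and homogeneous. Apply
these bounds with an exponent between $s(\ka)$ and $s$, and sum over
$j\ge0$. Finitely many negative $j$ are covered by \eqref{unit} with $R=1$.
On the remaining ball $|h|\le1$, so for $x_0\in O$ the corresponding part
of $u$ equals that of $\varphi_0$. This proves \eqref{main}.

Conversely, \eqref{main} for the data $\varphi_0=f$,
$\widetilde\varphi_1=|h|\widetilde f$ implies \eqref{unit} with the same
$s$. We test it on the two usual examples. If $h$ varies by at most
$R^{-1}$ on the spectrum of $f$, then $|Wf(x_0,\cdot)|=|f|$ for
$|x_0|\le R$. Hence $s\ge0$.

For the second example use the above coordinates, with $l$ increased if
necessary, and let $\widetilde f_0$ be the indicator of the set
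$\tau+\eta\in1+\beta^lO$, $\xi\in\beta^lO^d$. For $k\ge l$, this set is a
union of the boxes corresponding to caps. Let $u$ be constructed from
$f_0$ as above. Each non-zero $u_\theta$ then satisfies
$|u_\theta|=cq^{-dk}1_{\Pi_\theta}$, with $c$ independent of $k$. If a
point of $\Pi_\theta$ has $|y-t|=R$, then $|t|=R$ and
$\|x-tA\omega\|\le q^k$; this leaves a bounded number of possibilities for
$\theta$. Choose $x_0^*$ with $|2h^0x_0^*|=R$, and put
$f=Wf_0(x_0^*,\cdot)$. Then $\|f\|_{L_\infty}\le CR^{-(n-1)/2}$ and
$\|f\|_{L_2}=\|f_0\|_{L_2}$, so that
$$
\|f\|_{L_\ka}\le CR^{-(n-1)(1/2-1/\ka)}.
$$
The function $Wf$ is the translate of $Wf_0$ by $x_0^*$ in time, so its
norm over $|x_0|\le|x_0^*|$ is bounded below independently of $R$. By
\eqref{unit}, $1/\ka+s\ge(n-1)(1/2-1/\ka)$. Together with $s\ge0$, this
gives $s\ge s(\ka)$. $\qquad\blacksquare$

\end{document}
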